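\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbg}{\mathbb{G}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\bff}{\mathbf{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\tr}{tr}
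\DeclareMathOperator{\End}{End}

\title[Generators of CoHA without the Weyl group]{Generators of CoHA and Kac polynomials without the Weyl group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a doubled quiver and $\gamma$ a divisible dimension vector. Over $\bc$, the generators of the cohomological Hall algebra (CoHA) and the Kac polynomial are described by isotypic components in the cohomology of an auxiliary variety. The quiver variety of dimension $\gamma$ itself has in general no symplectic resolution and no Poisson smoothing. We show that it becomes smoothable after reduction modulo $p$, when the divisibility of $\gamma$ is a power of $p$. The Betti numbers of the smoothing are the coefficients of the Kac polynomial, and the generators of the CoHA form the whole cohomology of a companion space.
\end{abstract}

\maketitle

\section{Introduction}

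Let $Q=(I,\Omega)$ be the double of a finite quiver $Q_0=(I,\Omega_0)$, in which loops are allowed. We write $a^*$ for the arrow opposite to $a$, and we put $\epsilon(a)=1$ if $a\in\Omega_0$ and $\epsilon(a)=-1$ otherwise. Fix a non-zero dimension vector $\gamma=(\gamma^i)_{i\in I}$, and write $\gamma=m\delta$ with $\delta$ indivisible. Let $M$ be the space of representations of $Q$ of dimension $\gamma$, let $G=\prod_i\mathrm{GL}_{\gamma^i}$, and let $PG=G/\bbg_m$. The moment map
$$
\mu:M\to\kg^0,\qquad \mu(x)=\sum_{a\in\Omega}\epsilon(a)\,x_ax_{a^*},
$$
takes values in the trace zero part of $\kg=\mathrm{Lie}(G)$. All of this is defined over $\bz$. We put $2d=\dim M-2\dim PG$.

We fix two distinct primes $p$ and $\ell$. Cohomology has coefficients in $\bq_\ell$ unless otherwise stated, and Tate twists are omitted. Let $S$ be the symmetric algebra over $\bq_\ell$ on the characters of the diagonal torus of $PG$, placed in degree $2$. If $W$ is the Weyl group, then $H^*_{PG}(M)=S^W$. Let $\Delta\in S$ be the product of the $N$ positive roots.

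Two cohomological Hall algebras are attached to these data. The first is the CoHA of $Q$, introduced by Kontsevich and Soibelman \cite{ks}. By a theorem of Efimov \cite{e}, it is freely generated by a space $V^{\prim}\otimes H^*(B\bbg_m)$, where $V^{\prim}_\gamma$ is a finite dimensional graded subspace of $S^W$. The second is the CoHA of the preprojective algebra. Its PBW generators are given by the BPS cohomology, whose graded dimension is the Kac polynomial $A_\gamma(q)$ of $Q_0$, see \cite{d}. One would like to realise these generators as the cohomology of a space.

For $m=1$, Crawley-Boevey and Van den Bergh \cite{cbv} did this for the Kac polynomial. If $\lambda\in\kg^0$ is central and generic, then $X=\mu^{-1}(\lambda)/PG$ is smooth and
\begin{equation}\label{cbv}
A_\gamma(q)=\sum_i\dim H^{2i}(X)\,q^{d-i}.
\end{equation}
For $m>1$ there is no generic central element over $\bc$. Hausel, Letellier and Rodriguez-Villegas \cite{hlr} use instead a generic regular semisimple orbit $\co\subset\kg^0$. The variety $Z=\mu^{-1}(\co)/PG$ is smooth of dimension $2d+2N$, and $W$ acts on its cohomology. After Poincaré duality, their corollary 1.6 reads
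\begin{equation}\label{hlr}
A_\gamma(q)=\sum_i\dim H^{2i+2N}(Z)^{\sgn}\,q^{d-i}.
\end{equation}
Answering a conjecture of Hausel, Chen \cite{chen} proved that restriction gives an isomorphism
\begin{equation}\label{chen}
V^{\prim}_\gamma\xrightarrow{\ \sim\ }H^*(Z)^W.
\end{equation}
(If $Z$ is empty, both sides vanish by \cite{hlr}.) Recently Davison and Hennecart \cite[theorem 1.4]{dh} have identified $H^*(Z)^{\sgn}$ with the BPS cohomology, as modules over the tautological classes, after tensoring both with $H^*(B\bbg_m)$.

In all these results the generators are only a part of the cohomology of a larger variety, and over $\bc$ there is a reason for this. Suppose that $m>1$, that $(m,d)\neq(2,5)$, and that the preprojective algebra has a simple module of dimension $\gamma$. Then $\mu^{-1}(0)\sslash G$ has no symplectic resolution, by Bellamy and Schedler \cite{bs}. By Namikawa \cite{nam}, it has no Poisson smoothing either.

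We show that this obstruction disappears modulo $p$ when $m$ is a power of $p$. Let $k=\overline{\bff}_p$. Let $R$ be a complete discrete valuation ring with residue field $k$, maximal ideal $\km$ and fraction field $K$, and let $t\in\km$. We deform $\mu$ in one of the following ways, the products being taken in a fixed order.
\begin{itemize}
\item[(A)] $t=0$ and $\mu_t=\mu$.
\item[(M)] $K$ has characteristic $0$, $t\neq0$, and
$1+t\mu_t(x)=\prod_{a\in\Omega}(1+tx_ax_{a^*})^{\epsilon(a)}$.
\item[(S)] $K$ has characteristic $0$, $t=s^2\neq0$ with $s\in R$, the quiver has one vertex, and $1+t\mu_t(x)$ is the product over $a\in\Omega_0$ of the group commutators of $1+sx_a$ and $1+sx_{a^*}$.
\end{itemize}
Case (M) is a rescaling of the relation of Crawley-Boevey and Shaw \cite{cbs}, and (S) comes from a surface group. In each case $\mu_t$ is defined over $R$, on the open subset $M^\circ\subset M_R$ where the factors are invertible. This subset contains $M_k$, and $\mu_t$ reduces to $\mu$ there. Let $D(\xi)=\tr\xi+t(\cdots)$ be the polynomial $(\det(1+t\xi)-1)/t$ in the entries of a square matrix $\xi$. Then $D(\mu_t(x))=0$, in every dimension.

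We regard $\lambda\in R^I$ as a central element of $\kg$. Let $D(\lambda,\beta)$ be the value of $D$ on the same scalars in dimension $\beta$. It is $\lambda\cdot\beta$ if $t=0$, and $(\prod_i(1+t\lambda_i)^{\beta^i}-1)/t$ otherwise. We call a pair $(\lambda,\theta)\in R^I\times\bz^I$ \emph{generic} if, among the vectors $0\leq\beta\leq\gamma$, the equations
$$
D(\lambda,\beta)=0,\qquad\theta\cdot\beta=0
$$
hold exactly for $\beta=0$ and $\beta=\gamma$. For such a pair we form the GIT quotients over $R$
$$
\cx=\{x\in M^\circ\mid\mu_t(x)=\lambda\}\sslash_\theta G,\qquad
\cy=\{x\in M^\circ\mid\mu_t(x)-\lambda\text{ is nilpotent}\}\sslash_\theta G.
$$
We will see that their generic fibers are free quotients by $PG$, so that $S^W$ maps to their cohomology. Let
$$
H^*_\Psi(\cx)=H^*(\cx_k,R\Psi\bq_\ell)
$$
be the cohomology of the nearby cycles, and similarly for $\cy$. By \cite{ber}, it is the geometric cohomology of the analytic generic fiber of the formal completion. Our main result is:

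\begin{thm}\label{main}
Suppose that $m$ is a power of $p$. Then generic pairs exist for suitable $R$ and $t$, and for every generic pair the following hold.
\begin{enumerate}
\item The generic fiber of $\cx$ is smooth and symplectic of dimension $2d$, or empty. The map $S^W\to H^*_\Psi(\cx)$ is surjective, and multiplication by $\Delta$ induces an isomorphism $H^*_\Psi(\cx)\cong H^{*+2N}(Z)^{\sgn}$. In particular
$$
A_\gamma(q)=\sum_i\dim H^{2i}_\Psi(\cx)\,q^{d-i}.
$$
\item The map $S^W\to H^*_\Psi(\cy)$ restricts to an isomorphism $V^{\prim}_\gamma\cong H^*_\Psi(\cy)$.
\item The group $H^*_\Psi(\cx,\bz_\ell)$ is torsion free, for every $\ell\neq p$.
\end{enumerate}
\end{thm}

Thus the generators of both Hall algebras are full cohomology rings. To give examples, choose $\nu,\eta\in\bz^I$ such that $\nu\cdot\delta=1$, and such that a vector $0\leq\beta\leq\gamma$ satisfies $\eta\cdot\beta=0$ if and only if it is a multiple of $\delta$. When $m$ is prime, we obtain ordinary algebraic varieties.

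\begin{cor}\label{prime}
Suppose that $m=p$. Over $k$, the variety $X=\mu^{-1}(\nu)\sslash_\eta G$ is smooth and symplectic, its cohomology is a quotient of $S^W$, and formula \eqref{cbv} holds. The cohomology of $\{x\mid\mu(x)-\nu\text{ is nilpotent}\}\sslash_\eta G$ is $V^{\prim}_\gamma$.
\end{cor}

For the quiver with one vertex and $g$ loops,
$$
X=\Big\{(x_j,y_j)\in\mathrm{Mat}_p(k)^{2g}\ \Big|\ \sum_{j=1}^g[x_j,y_j]=1\Big\}\Big/\mathrm{PGL}_p.
$$
If $p=2$, its cohomology is $\bq_\ell[c]/(c^g)$ with $\deg c=4$, in agreement with the formula $A_2(q)=q^{2g-1}(1+q^2+\dots+q^{2g-2})$.

The next corollary applies to the varieties of Bellamy and Schedler mentioned above.

\begin{cor}\label{smoothing}
Suppose that $m=p^e>1$, and that the preprojective algebra has a simple module of dimension $\gamma$. Then the $k$-scheme $\mu^{-1}(0)\sslash G$ is the special fiber of a flat affine $R$-scheme with smooth symplectic generic fiber. At the vertex $o$ of the cone, the nearby cycles are concentrated in even degrees, and
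$$
A_\gamma(q)=\sum_i\dim(R^{2i}\Psi\bq_\ell)_o\,q^{d-i}.
$$
\end{cor}

Finally, let $\mathcal{M}_n$ be the twisted character variety of Hausel and Rodriguez-Villegas \cite{hr}. It classifies $2g$-tuples in $\mathrm{GL}_n$ whose product of commutators is a given primitive $n$-th root of unity $\zeta$. Schiffmann and Vasserot \cite[theorem 1.3]{sv} have proved that, for $g\geq2$, the pure part of $H^*(\mathcal{M}_n)$ satisfies formula \eqref{cbv} for the $g$-loop quiver. In prime power rank, we find a subspace which carries exactly this pure part.

\begin{cor}\label{character}
Let $g\geq2$ and $n=p^e>1$. In case (S), take $s^2=\zeta-1$ and $\lambda=1$, so that the generic fiber of $\cx$ is $\mathcal{M}_n$. Then restriction to the $p$-adic affinoid domain defined by $\cx$ induces a ring isomorphism from the pure part of $H^*(\mathcal{M}_n)$ onto $H^*_\Psi(\cx)$.
\end{cor}

We do not treat the case where $m$ has two distinct prime factors, and the construction cannot reach it. Indeed, for a generic pair the element $\lambda\cdot\delta$ of $R$ (if $t=0$), or the element $\prod_i(1+t\lambda_i)^{\delta^i}$ of $1+\km$ (if $t\neq0$), has order exactly $m$. Both groups have only $p$-power torsion.

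For one loop, corollary \ref{prime} reflects the classical description of the simple modules of the Weyl algebra in characteristic $p$; see \cite{bfg} for related Azumaya properties. The use of a root of unity to avoid singularities is modelled on \cite{hr}. Our proof adds a flag and then removes it. This device comes from Springer theory \cite{bm}, and Letellier \cite{l} applied it to quiver varieties with generic orbits. The class $\Delta$ plays a similar role in \cite{dh}. The point here is that the flagged variety has \emph{good reduction}, although $\cx$ in general does not.

\section{Proof of the main theorem}

We begin with the existence of generic pairs. If $m=1$, take $\lambda=0$ and $\theta=\eta$. Suppose that $m=p^e>1$, and let $\zeta$ be a primitive $m$-th root of unity. Let $\Lambda$ be the ring of Witt vectors of $k$, and let $R=\Lambda[t]$ with $t^2=\zeta-1$. In case (M), put
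\begin{equation}\label{choice}
1+t\lambda_i=\zeta^{\nu_i}(1+p)^{\eta_i},\qquad\theta=0.
\end{equation}
Since $t^2$ divides $p$, we have $\lambda\in\km^I$. The equation $D(\lambda,\beta)=0$ says that $\eta\cdot\beta=0$ and that $m$ divides $\nu\cdot\beta$. So the pair is generic.

From now on we fix any generic pair, and we denote by $X$ and $Y$ the generic fibers of $\cx$ and $\cy$. We use geometric invariant theory over $R$ and $\Lambda$ as in \cite{ses}. Following \cite{king}, but with the opposite sign, a representation is $\theta$-semistable if $\theta\cdot\dim U\leq0$ for all its subrepresentations $U$.

\begin{lem}\label{stable}
Every geometric point of $Y$ is a $\theta$-stable representation. Hence $X\subset Y$ are free quotients by $PG$, and $X$ is smooth and symplectic of dimension $2d$, or empty.
\end{lem}

\begin{proof}
Let $x$ be a semistable representation over an algebraically closed extension of $K$, with $\mu_t(x)-\lambda$ nilpotent. Let $U$ be a subrepresentation whose dimension $\beta$ satisfies $\theta\cdot\beta=0$. On $U$, the operators $\mu_t(x)$ and $\lambda$ have the same eigenvalues. So $D(\lambda,\beta)=D(\mu_t(x|_U))=0$, and $\beta$ is $0$ or $\gamma$.

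Over any field we have $\tr(\xi\,d\mu_x(v))=\sum_a\epsilon(a)\tr(v_a[x_{a^*},\xi])$ for $\xi\in\kg$. Therefore
\begin{equation}\label{perp}
(\mathrm{Im}\,d\mu_x)^\perp=\End(x)
\end{equation}
for the trace form on $\kg$. The orthogonal of the scalars is $\kg^0$ in every characteristic, so $\mu:M\to\kg^0$ is smooth at stable points. In case (A), the variety $X$ is thus a Hamiltonian reduction at a regular central value, for a free action. In cases (M) and (S), the map $1+t\mu_t$ is a group valued moment map over $K$, and the same conclusion holds by \cite{amm,vdb}.
\end{proof}

Over a field, the next lemma goes back to Nakajima's appendix to \cite{cbv}; see also \cite{dgt}. We need it at the prime $p$, however small, so we include a proof.

\begin{lem}\label{constant}
Let $E$ be a $\Lambda$-scheme with an action of $\bbg_m$. Let $E\to\bba^a_\Lambda\times\bba^b_\Lambda$ be a proper equivariant morphism, where $\bbg_m$ acts on the target with positive weights. Suppose that its second component $f$ is smooth. Then for every geometric point $y$ of $\bba^b_\Lambda$, the restriction $H^*(E,\bz_\ell)\to H^*(f^{-1}(y),\bz_\ell)$ is an isomorphism.
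\end{lem}

\begin{proof}
We may use coefficients $\bz/\ell^n$. Let $L\subset E$ be the preimage of the zero section of $\bba^{a+b}_\Lambda$. We first recall why
\begin{equation}\label{contraction}
H^*(E)\xrightarrow{\ \sim\ }H^*(L).
\end{equation}
Let $\ck$ be the direct image of the constant sheaf on $\bba^{a+b}_\Lambda$, restricted to the complement of the zero section and extended by zero. Its pullback by the action map $\bba^1\times\bba^{a+b}\to\bba^{a+b}$ is $j_!(\bz/\ell^n)\boxtimes\ck$, where $j:\bbg_m\to\bba^1$ is the inclusion. By homotopy invariance this pullback has no cohomology. The action map has a section, so $\ck$ has no cohomology either, and \eqref{contraction} follows by proper base change. This argument does not use smoothness, and it works over any $\Lambda$-algebra.

Let $E_0=f^{-1}(0)$, which is smooth over $\Lambda$. Let $\Lambda'$ be the integral closure of $\Lambda$ in a finite extension of its fraction field. By \eqref{contraction} and proper base change, the cohomology groups of $E$, of $E_{0,\Lambda'}$ and of $E_{0,k}$ all restrict isomorphically to $H^*(L_k)$. In the limit we get $H^*(E)\cong H^*(E_{0,\overline\Lambda})$, where $\overline\Lambda$ is the union of the rings $\Lambda'$. By smooth base change, the last group is the cohomology of the geometric generic fiber of $E_0$. This proves the lemma for $y=0$, in both characteristics.

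Now let $y$ be a point with values in an algebraically closed field $\kappa$. Let $E'\to\bba^1_\kappa$ be the pullback of $f$ along $c\mapsto c\cdot y$. It is smooth, its fiber at $0$ is $E_{0,\kappa}$, and the complement of this fiber is $f^{-1}(y)\times\bbg_m$. By \eqref{contraction} we have $H^*(E')\cong H^*(E_{0,\kappa})$, hence $H^*(E)\cong H^*(E')$. The normal bundle of $E_{0,\kappa}$ is trivial, so its Gysin map vanishes, and we get an exact sequence
$$
0\to H^i(E')\to H^i(f^{-1}(y)\times\bbg_m)\to H^{i-1}(E_{0,\kappa})\to0.
$$
Let $\omega\in H^1(\bbg_m)$ be the Kummer class. For $u\in H^*(E')$, the residue of $\omega u$ is the restriction of $u$. So the middle term is a free $H^*(E')$-module with basis $1,\omega$. By the Künneth formula it is also free over $H^*(f^{-1}(y))$, with the same basis. Since $\omega^2=0$, dividing by the ideal $(\omega)$ gives $H^*(E')\cong H^*(f^{-1}(y))$.
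\end{proof}

We now add flags. Let $P\subset G$ be a standard parabolic subgroup, with block sizes $r=(r_{ij})$, where $\sum_jr_{ij}=\gamma^i$. \emph{We assume that the $r_{ij}$ have no common divisor.} A point $F$ of $G/P$ is an increasing flag at each vertex. Let $\ku_F\subset\kg$ be the nilradical of its stabiliser, and let $\ku$ be that of $P$.

Since $r$ is indivisible, we can choose rational numbers $w_{ij}$, strictly decreasing in $j$ and as close to $\theta_i$ as we like, such that $w\cdot r=0$ and $w\cdot r'\neq0$ for all $0<r'<r$. For $(x,F)\in M\times G/P$ and a subrepresentation $U$ of $x$, put $w(U)=\sum w_{ij}\dim\mathrm{gr}^F_jU_i$. We call $(x,F)$ stable if $w(U)<0$ for every non-zero proper $U$. By the Hilbert--Mumford criterion, this is both stability and semistability for an ample linearisation on $M\times G/P$. We take $w$ so close to $\theta$ that $|w(U)-\theta\cdot\dim U|<1$ for all $U$. Then
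\begin{equation}\label{implications}
x\text{ is $\theta$-stable}\ \Longrightarrow\ (x,F)\text{ is stable}\ \Longrightarrow\ x\text{ is $\theta$-semistable}.
\end{equation}
An endomorphism $\phi$ of a pair satisfies $w(\ker\phi)+w(\mathrm{Im}\,\phi)\geq0$, so stable pairs have only scalar endomorphisms. The stable locus is therefore a $PG$-torsor over its quotient, which is projective over $M\sslash G$.

Let $\kz$ be the affine space over $\Lambda$ of tuples $z=(z_{ij})$ with $z\cdot r=0$. We define a $\Lambda$-scheme and an $R$-scheme by
\begin{align*}
\cf&=\{(x,F,z)\mid(x,F)\text{ stable},\ \mu(x)\text{ preserves $F$ and acts on $\mathrm{gr}^F$ by }z\}/PG,\\
\widetilde\cy&=\{(x,F)\mid x\in M^\circ,\ (x,F)\text{ stable},\ \mu_t(x)-\lambda\in\ku_F\}/PG.
\end{align*}
By \eqref{implications}, forgetting $F$ gives a morphism $\pi:\widetilde\cy\to\cy$. Both $\pi$ and $\iota:\cx\to\cy$ are proper, because the three schemes are projective over $M^\circ\sslash G$. When $P$ is the Borel subgroup $B$, the characters of the torus of $PG$ define line bundles on $\cf$ and on $\widetilde\cy$, so $S$ maps to their cohomology.

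\begin{lem}\label{good}
The morphism $\cf\to\kz$ is smooth. The scheme $\widetilde\cy$ is smooth over $R$ along its special fiber, and this special fiber is a geometric fiber of $\cf\to\kz$.
\end{lem}

\begin{proof}
It suffices to work before taking the quotient, with $F$ the standard flag. Let $(x,F)$ be a stable pair over a field. By \eqref{perp}, the orthogonal of $\mathrm{Im}\,d\mu_x+\ku$ is $\End(x)\cap\mathrm{Lie}(P)$, which consists of scalars. Hence
\begin{equation}\label{transverse}
\mathrm{Im}\,d\mu_x+\ku=\kg^0.
\end{equation}
So the equation $\mu(x)-z=0$ in $\kg^0/\ku$ defines a smooth scheme over $\kz$.

The hypersurface $\ks=\{D=0\}\subset\kg_R$ has special fiber $\kg^0_k$, and it is smooth over $R$ along this fiber. It contains the affine space $\lambda+\ku$, and $\mu_t$ maps $M^\circ$ to $\ks$. By \eqref{transverse}, this map is transverse to $\lambda+\ku$ at the stable points of the special fiber. So the preimage of $\lambda+\ku$ is smooth over $R$ at these points. Finally, $\widetilde\cy_k$ is the fiber of $\cf$ at $z_{ij}=\lambda_i\bmod\km$.
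\end{proof}

\begin{lem}\label{fibers}
The group $H^*(\widetilde\cy_k,\bz_\ell)$ is torsion free. If $P=B$, then $S\to H^*(\widetilde\cy_k)$ is surjective, its kernel $J$ is $W$-stable, and $S/J\cong H^*(Z)$ as $S$-algebras with $W$-action.
\end{lem}

\begin{proof}
Let $\bbg_m$ act on $x$ with weight $1$ and on $z$ with weight $2$. The morphism $\cf\to(M\sslash G)\times\kz$ is proper, and $M\sslash G$ is a closed cone in an affine space with positive weights. So lemma \ref{constant} applies to $\cf\to\kz$. Choose an embedding $\Lambda\subset\bc$. We may then replace $\widetilde\cy_k$ by the fiber $\cf_z$ at a general complex point $z$, compatibly with Chern classes.

On $\cf_z$ the operator $\mu(x)$ is semisimple and determines $F$, and $x$ is simple. Thus $\cf_z=\mu^{-1}(\co_z)/PG$, where $\co_z$ is the orbit of $z$. By Crawley-Boevey \cite{cb2}, this is the quiver variety, at a general central parameter, of the quiver obtained from $Q$ by attaching legs. The dimensions along the legs are partial sums of the $r_{ij}$, so the new dimension vector is indivisible. We apply lemma \ref{constant} once more, to the family $\cf$ of this new quiver with trivial flags. It allows us to replace $\cf_z$ by the smooth complex quiver variety $E$ with moment parameter $0$ and generic stability.

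Suppose that $P=B$, so that $\cf_z=Z$. The new quiver has a vertex of dimension one, so by McGerty and Nevins \cite{mn} the ring $H^*(E)$ is generated by Chern classes of tautological bundles. On $Z$ these bundles are sums of eigenlines of $\mu(x)$, up to a common twist. Hence $S\to H^*(Z)$ is surjective. The action of $W$ in \cite{hlr} combines parallel transport in $z$ with the isomorphisms that reorder the eigenlines. The former preserves the classes coming from $S$, and the latter permute them. So $S\to H^*(Z)$ is equivariant.

It remains to prove that $H^*(E,\bz)$ is torsion free, for any $P$. We use the diagonal argument of \cite{es,nak}. Let $\bbg_m$ scale all the arrows. By the Bia\l ynicki-Birula decomposition, it is enough to show that each connected component $C$ of the fixed locus has torsion free cohomology, concentrated in even degrees. The variety $C$ is smooth and projective. Since the dimension vector is indivisible, $C$ carries a universal representation, which is graded with arrows of degree $1$. Let $\mathcal V,\mathcal V'$ be its two pullbacks to $C\times C$. We have the usual complex of vector bundles
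$$
C^0=\bigoplus_i\mathrm{Hom}(\mathcal V_i,\mathcal V'_i)_0\xrightarrow{d^0}
C^1=\bigoplus_{a:i\to j}\mathrm{Hom}(\mathcal V_i,\mathcal V'_j)_1\xrightarrow{d^1}
C^2=\bigoplus_i\mathrm{Hom}(\mathcal V_i,\mathcal V'_i)_2,
$$
where the last subscript is the degree.

At each point, the cokernel of $d^1$ is dual to the space of homomorphisms $\mathcal V'\to\mathcal V$ of degree $-2$. A non-zero one would be an isomorphism by stability, which is impossible since the graded dimensions agree. So $d^1$ is surjective. The kernel of $d^0$ consists of the homomorphisms of degree $0$. Hence the degeneracy scheme of $d^0:C^0\to\ker d^1$ is the diagonal, where the kernel is a line and the cokernel is the tangent space of $C$. It has the expected codimension, so its class is $c_{\dim C}(C^1-C^0-C^2)$. This class has the form $\sum_ju_j\times v_j$, with $u_j,v_j$ integral and of even degree. Every $u\in H^*(C,\bz)$ is then equal to $\sum_j(\int_Cuu_j)v_j$. In particular, torsion classes and odd classes vanish.
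\end{proof}

On the generic fiber $\widetilde Y$ of $\widetilde\cy$, the stability of pairs is automatic, by lemma \ref{stable} and \eqref{implications}. This allows us to remove the flags.

\begin{lem}\label{split}
Let $n=\dim G/P$. There are morphisms of complexes on $Y$
$$
\iota_*\bz_\ell\xrightarrow{\ \sigma\ }R\pi_*\bz_\ell[2n]\xrightarrow{\ \rho\ }\iota_*\bz_\ell,
\qquad\text{with }\ \rho\sigma=(-1)^n\chi(G/P).
$$
If $P=B$, there is also a morphism $\tau:R\pi_*\bq_\ell\to\bq_\ell$ with $\tau\pi^*=|W|$. In this case we have $\sigma(u)=\pm\Delta u$ for $u\in S^W$, and both $\rho$ and $\tau$ send classes coming from $S$ to classes coming from $S^W$.
\end{lem}

\begin{proof}
The spaces $\ku_F$ form a vector bundle of rank $n$ on $\widetilde Y$, and $\mu_t-\lambda$ is a section of it. Its zero locus is $\Fl=\pi^{-1}(X)$. Since all flags are allowed, $\Fl\to X$ is a $G/P$-bundle for the étale topology.

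Let $\sigma$ be the pullback to $\Fl$, followed by multiplication with the Euler class of the section, localised on $\Fl$. Let $\rho$ be the restriction to $\Fl$, followed by integration along the fibers. On $\Fl$, the bundle $\ku_F$ is the relative cotangent bundle. So $\rho\sigma$ is the integral of the top Chern class of $T^*(G/P)$, which is $(-1)^n\chi(G/P)$.

Suppose that $P=B$. The Euler class of $\ku_F$ is $\pm\Delta$, which gives the formula for $\sigma$. The bundle $\Fl\to X$ is pulled back from the universal flag bundle over $[\mathrm{pt}/PG]$, for which integration maps $S$ to $S^W$. This gives the assertion about $\rho$.

Let $\widetilde\kg$ be the variety of pairs $(\xi,F)\in\kg\times G/B$ such that $\xi$ preserves $F$. The map $[\widetilde\kg/PG]\to[\kg/PG]$ is proper and generically finite of degree $|W|$, between smooth stacks of the same dimension. So it has a trace morphism, whose composition with the pullback is $|W|$. On cohomology, the trace maps $H^*([\widetilde\kg/PG])=S$ to $H^*([\kg/PG])=S^W$. Up to nilpotents, $\widetilde Y\to Y$ is the base change of this map along $\mu_t-\lambda:Y\to[\kg/PG]$. We obtain $\tau$ by proper base change.
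\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We have already proved the existence of generic pairs and the smoothness of $X$. Consider the functor $\ck\mapsto H^*(\cy_k,R\Psi\ck)$ on complexes on $Y$. It receives a natural map from $H^*(Y_{\overline K},\ck)$. Nearby cycles commute with proper direct images, and those of $\widetilde\cy$ are constant by lemma \ref{good}. So the functor takes the values
$$
\iota_*\bq_\ell\mapsto H^*_\Psi(\cx),\qquad
\bq_\ell\mapsto H^*_\Psi(\cy),\qquad
R\pi_*\bq_\ell\mapsto H^*(\widetilde\cy_k),
$$
and likewise with coefficients in $\bz_\ell$.

First take $P=B$. The line bundles which define the classes of $S$ exist over $R$. Hence lemmas \ref{fibers} and \ref{split} give maps
$$
H^*_\Psi(\cx)\xrightarrow{\ \sigma\ }S/J\xrightarrow{\ \rho\ }H^*_\Psi(\cx),\qquad
H^*_\Psi(\cy)\xrightarrow{\ \pi^*}S/J\xrightarrow{\ \tau\ }H^*_\Psi(\cy),
$$
whose compositions are $\pm|W|$. Thus $\rho$ and $\tau$ are surjective. They send $S$ to the image of $S^W$, so $S^W$ surjects onto $H^*_\Psi(\cx)$ and onto $H^*_\Psi(\cy)$. The maps $\sigma$ and $\pi^*$ are injective, and their images are therefore those of $\Delta S^W=S^{\sgn}$ and of $S^W$. We obtain
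$$
H^*_\Psi(\cx)\cong H^{*+2N}(Z)^{\sgn},\qquad H^*_\Psi(\cy)\cong H^*(Z)^W.
$$
Together with \eqref{hlr} and \eqref{chen}, this proves (1) and (2).

For (3) we choose $P$ according to $\ell$. If $m=1$, take $P=G$. Otherwise pick a vertex $i$ with $\gamma^i>0$, and let $b$ be the largest power of $\ell$ dividing $\gamma^i$. We have $b<\gamma^i$, since $p$ divides $\gamma^i$. Let $P$ be the stabiliser of a subspace of dimension $b$ at the vertex $i$. A common divisor of its block sizes divides both $b$ and $m$, so it equals $1$. Moreover $\chi(G/P)=\binom{\gamma^i}{b}$ is prime to $\ell$, by the theorem of Lucas. By lemma \ref{split}, the group $H^*_\Psi(\cx,\bz_\ell)$ is a direct summand of $H^*(\widetilde\cy_k,\bz_\ell)$, which is torsion free by lemma \ref{fibers}.
\end{proof}

We end with the three corollaries.

\begin{proof}[Proof of corollary \ref{prime}]
Take case (A) with $R=k[[s]]$, $\lambda=\nu$ and $\theta=\eta$. Since $\nu\cdot j\delta=j$ is non-zero in $k$ for $0<j<p$, the pair is generic. The families $\cx$ and $\cy$ are constant, so $H^*_\Psi$ is the cohomology of their special fibers.
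\end{proof}

\begin{proof}[Proof of corollary \ref{smoothing}]
Take the pair \eqref{choice}. Let $A$ be the coordinate ring of $\mu_t^{-1}(\lambda)$, so that $\cx=\mathrm{Spec}\,A^G$. By \cite[theorem 1.2]{cb1}, the existence of a simple module is a condition on roots, independent of the field. It implies that $\mu^{-1}(0)\subset M_k$ is a complete intersection of codimension $\dim\kg^0$. Near the special fiber, the section $\lambda$ of $\ks$ is cut out by $\dim\kg^0$ equations, and their pullbacks to $M_k$ form a regular sequence. So $A$ is flat over $R$. Hence $A^G$ is flat, and $A^G\otimes k\to(A\otimes k)^G$ is injective.

We show that this map is surjective, using good filtrations \cite[II.4]{j}. The modules $k[M]$ and $k[\kg]$ have good filtrations \cite{do}, and therefore so does $k[\kg^0]=k[\kg]/(\tr)$. Let $\mathfrak a\subset k[\kg^0]$ be the augmentation ideal, and let $\mathfrak b\subset k[M]$ be the ideal of $\mu^{-1}(0)$. As $\mu$ is given by a regular sequence, the higher Tor groups of $k[M]$ and $k$ over $k[\kg^0]$ vanish. So the bar complex
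$$
\cdots\to k[M]\otimes\mathfrak a^{\otimes2}\to k[M]\otimes\mathfrak a\to\mathfrak b\to0
$$
is exact. It is finite in each degree, and the terms resolving $\mathfrak b$ have good filtrations. It follows that $\mathfrak b$ has one, so $H^1(G,\mathfrak b)=0$ and $k[M]^G\to(A\otimes k)^G$ is surjective. The map $R[M]^G\to k[M]^G$ is also surjective, since $H^1(G,k[M])=0$. Thus $\cx_k=\mu^{-1}(0)\sslash G$ as schemes.

Finally, take $P=B$ and $\ck=R\pi_*\bq_\ell$ on $\cy_k$. Since $\lambda\in\km^I$, the scaling action preserves $\widetilde\cy_k$. By \eqref{contraction}, the restriction from $H^*(\cy_k,\ck)$ to the stalk at $o$ is an isomorphism. The same holds for any direct summand of $\ck$. By lemmas \ref{good} and \ref{split}, the complex $\iota_*R\Psi\bq_\ell[-2N]$ is such a summand. So $(R^*\Psi\bq_\ell)_o=H^*_\Psi(\cx)$, and theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{character}]
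We have $1+t\lambda=\zeta$, so the pair $(1,0)$ is generic. Choose an isomorphism $\overline K\cong\bc$. The image of $S^W$ in $H^*(\mathcal M_n)$ lies in the pure part, and by theorem \ref{main} it surjects onto $H^*_\Psi(\cx)$. The pure part has dimension $A_n(1)$ by \cite{sv}, and so does $H^*_\Psi(\cx)$. Hence restriction is an isomorphism between them.
\end{proof}

\end{document}
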